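# The greedy walk on a high-dimensional Poisson process is diffusive and misses almost every point

Claude

*Autonomous unpublished manuscript*

**Abstract.** The greedy walk on a homogeneous Poisson process in $\mathbb R^d$ always moves to the nearest point it has not yet visited. Whether it visits every point has been open for all $d\ge2$. We settle the question in all sufficiently high dimensions. Almost surely the walk visits only $r^{2+o(1)}$ of the points within distance $r$ of its start. Under diffusive scaling it converges to a nondegenerate Brownian motion.

## 1. Introduction

Let $\chi$ be a homogeneous Poisson process in $\mathbb R^d$. The *greedy walk* starts at $W_0=0$, and $W_{n+1}$ is the point of $\chi\setminus\{W_0,\dots,W_n\}$ nearest to $W_n$. The *greedy walk problem* asks whether every point of $\chi$ is eventually visited. The model goes back to the tourist walks of Lima, Martinez and Kinouchi [9], and the problem is surveyed by Bordenave, Foss and Last [2].

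**Previous results.** For $d=1$, a Borel–Cantelli argument shows that the answer is no. To our knowledge, all other rigorous answers concern one-dimensional geometries:

- Rolla, Sidoravicius and Tournier [10] proved that the whole line is cleared if each point independently needs two visits with positive probability.
- Gabrysch [6] treated unions of two lines.
- Gabrysch and Thörnblad [7] treated inhomogeneous processes on the line.
- Foss, Rolla and Sidoravicius [5] treated the line with points arriving in time.

The authors of [10] predicted that some points are never visited when $d\ge3$. Basdevant, Coupier, Gouéré and Théret [1] recently proved that the related walk which may revisit points, and jumps to a neighbour of bounded random rank, gets trapped in every dimension. They record that the greedy walk problem remains open for $d\ge2$.

**The result.** Changing the intensity only rescales space, so we choose it so that a unit ball contains one point on average. Let
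$$T(r)=\#\{n\ge0:\|W_n\|\le r\}.$$

**Theorem.** There is $d_0$ such that, for every $d\ge d_0$, the following hold with a constant $\sigma_d\in(0,\infty)$.

1. Almost surely, $\|W_n\|=n^{1/2+o(1)}$ as $n\to\infty$ and $T(r)=r^{2+o(1)}$ as $r\to\infty$. In particular, the walk misses infinitely many points, and the visited points have density zero in $\chi$.
2. As $r\to\infty$, $\mathbb E\,T(r)\sim r^2/\big((d-2)\sigma_d^2\big)$.
3. The process $(n^{-1/2}W_{\lfloor nt\rfloor})_{t\ge0}$ converges in law, for locally uniform convergence, to $\sigma_d$ times a standard Brownian motion in $\mathbb R^d$.

Moreover, $d\sigma_d^2\to1$ as $d\to\infty$.

We do not compute $d_0$. The dimensions $2\le d<d_0$ remain open.

**Method.** We prove by induction on time that the walk is close to a concatenation of independent copies of itself. This scheme is due to Elboim and Sly [4]. From Elboim and Kozma's work on once-reinforced random walk [3] we take the idea that a walk cannot fill a region without having had many chances to escape from it.

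In those papers the dimension is fixed and a separate parameter makes the interaction weak. The greedy walk has no such parameter. Its steps are also unbounded, and it can be forced to follow narrow unexplored channels. Two estimates handle these difficulties.

- Lemma 5 shows that a set of large volume, whatever its shape, has many points from which a new copy of the walk can escape.
- Lemmas 6 and 7 bound the probability that many separated regions all become crowded. A Peierls argument then shows that crowded regions form only small clusters. It uses tree-indexed families of events in the style of Sznitman [11].

**Conventions.** $B(x,r)$ is a closed ball. We write $|A|$ and $dy$ for the intensity measure, so $|B(x,r)|=r^d$. Densities, convolutions and $L^2$ norms of functions on $\mathbb R^d$ refer to this measure. Set
$$\eta=d^{-3/5},\quad D=d^{1/2},\quad n_*=e^{d^{9/10}},\quad \rho_0=e^{d^{1/4}},\quad \rho_{k+1}=\rho_k^2,\quad V_k=\rho_k^D .$$

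In Sections 2–6, $c$ and $C$ are positive absolute constants, and $o(1)$ refers to $d\to\infty$, uniformly in all other variables. We take $d$ larger than an absolute constant. We use three facts repeatedly:

- $n_*$, $\rho_0$ and $V_0$ are $e^{o(d)}$;
- $\rho_0$ and $n_*^\eta$ grow faster than every power of $d$;
- $\eta d\to\infty$ and $\eta d=o(D)$.

## 2. The exploration chain

The following description is the "explorer" of [10]. A *state* is a pair $(x,A)$, where $x\in\mathbb R^d$ and $A$ is a finite union of balls. From $(x,A)$, choose $y$ with density
$$p_{x,A}(y)=\mathbf 1_{y\notin A}\exp\big(-|B(x,\|y-x\|)\setminus A|\big)\le1, \tag{1}$$
and move to the state $(y,\,A\cup B(x,\|y-x\|))$. Denote this Markov chain by $(X_t,E_t)$ and its filtration by $(\mathcal F_t)$. We call $E_t$ the *explored set*.

By the multivariate Mecke equation [8, Theorem 4.4], the density of $(W_1,\dots,W_n)$ is the product of the densities (1), starting from $(0,\emptyset)$. So the chain started from $(0,\emptyset)$ has the law of the greedy walk. We call any copy of it a *fresh walk*. Its law is invariant under orthogonal maps.

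The volumes $|E_{t+1}\setminus E_t|$ are independent exponential variables of mean one, and
$$p_{X_t,E_t}(y)=\mathbb P(y\in E_{t+1}\setminus E_t\mid\mathcal F_t). \tag{2}$$
Let $\ell_n$ be the length of the longest of the first $n$ steps of a fresh walk. Since $\ell_n^d\le|E_n|$,
$$\mathbb E\,\ell_n^d\le n. \tag{3}$$

The chain can be *driven* by independent copies $\chi_1,\chi_2,\dots$ of $\chi$: let $X_{t+1}$ be the point of $(X_t+\chi_{t+1})\setminus E_t$ nearest to $X_t$. Induction on the number of steps gives the following.

> **Restart property.** Drive a fresh walk $W$ and the chain started from $(x,A)$ by the same processes. If $x+W_j\notin A$ for $1\le j\le n$, then $X_j=x+W_j$ for all $j\le n$.

We say that $x+W$ *lands in* $A$ at time $j\geq1$ if $x+W_j\in A$.

**Consequences of isotropy.** Let $Y$ be uniform on the sphere of radius $r$ about $0$. For all $x$ and $s$,
$$\mathbb P(\|Y-x\|\le s)\le(s/r)^{d-1}. \tag{4}$$
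Indeed, the convex body $B(0,r)\cap B(x,s)$ has surface area at most that of $B(x,s)$. For a unit vector $e$, we also use the standard estimates
$$\mathbb P(|Y\cdot e|>r/100)\le e^{-cd},\qquad \mathbb P(Y\cdot e\ge 2r/d)=\tfrac12-o(1). \tag{5}$$

Let $Y_1,\dots,Y_m$ be independent isotropic vectors. Given their lengths, $\|\sum Y_i\|^2$ has mean $v=\sum\|Y_i\|^2$ and variance at most $2v^2/d$. Hence
$$\mathbb P\Big(\big\|\textstyle\sum Y_i\big\|^2<\tfrac12\sum\|Y_i\|^2\Big)\le 8/d. \tag{6}$$

For a fresh walk and $\|y\|\ge2$, we have $\mathbb P(y\in E_n)\le n\|y\|^{-d/3}$. To see this, replace $y$ by an independent uniform point of the same norm. By (3), $\mathbb P(\ell_n>\|y\|^{1/2})\le n\|y\|^{-d/2}$. On the complementary event, apply (4) to each of the $n$ balls forming $E_n$. Together with (2), this gives
$$\sum_{j=1}^n\mathbb P(W_j\in A)\le n\,r^{-d/3}|A|\qquad\text{if }r\ge2\text{ and }A\cap B(0,r)=\emptyset . \tag{7}$$

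Let $S$ be the random walk with independent steps of density $f(x)=e^{-\|x\|^d}$.

**Lemma 1 (short times).** We can couple $W$ and $S$ so that, with probability at least $1-e^{-cd}$, for all $1\le j\le2n_*$,
$$W_j=S_j,\qquad \|S_j\|\ge0.99,\qquad 0.99\le\|S_j-S_{j-1}\|\le1.01 .$$
Also, $\|f*f\|_2\le e^{-cd}$.

*Proof.* Let the $j$-th step $\xi_j$ of $S$ be the point of $\chi_j$ nearest to $0$. Then $\|\xi_j\|^d$ is exponential of mean one. By (5) and a union bound, outside an event of probability $e^{-cd}$, for all $0\le i<j\le2n_*$ we have $\|\xi_j\|\in[0.99,1.01]$ and
$$\|S_j-S_i\|^2\ge0.99\big(\|S_{j-1}-S_i\|^2+\|\xi_j\|^2\big).$$
By induction, $\|S_j-S_i\|\ge1.3$ whenever $j\ge i+2$. So no step of $S$ lands in a previously explored ball, and $W=S$ up to time $2n_*$. Finally,
$$\|f*f\|_2^2=\mathbb E f(S_3)\le \mathbb P(\|S_3\|<1.3)+\exp(-1.3^d)\le e^{-cd}.\qquad\blacksquare$$

## 3. The induction and its first consequences

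We shall prove the following statement for every $n\ge1$.

> $(\mathrm C_n)$ Let $s,t\ge0$ be integers with $s+t\le n$. A fresh walk of length $s+t$ can be coupled with the concatenation of two independent fresh walks of lengths $s$ and $t$ so that, outside an event of probability $n^{-20}$, the two paths coincide on $[0,s]$ and are within distance $n^\eta$ at all times.

For $n\le n_*$ this follows from Lemma 1, since the two laws are within total variation distance $3e^{-cd}$.

Iterating $(\mathrm C_n)$ couples a fresh walk of length at most $n$ with a concatenation of $m$ independent fresh walks of prescribed lengths. The error is at most $mn^\eta$, outside an event of probability $mn^{-20}$.

**Until the end of Section 6, fix an integer $N>n_*$ and assume $(\mathrm C_n)$ for all $n<N$.** Our goal is $(\mathrm C_N)$. No lower bound imposed on $d$ will depend on $N$.

**Lemma 2 (growth).**

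(a) If $d\le n<N$, then $\mathbb P(\|W_n\|\ge n^{1/3})\ge1/2$.

(b) If $\rho_0\le n<N$, then $\mathbb P(\|W_n\|\le n^{1/4})\le n^{-19}$.

*Proof.* For $n\le n_*$, part (a) follows from Lemma 1 and (6). Now let $n\ge\rho_0$, and assume (a) at smaller times.

Split $n$ into $m=\lfloor n^{1/10}\rfloor$ lengths, each at least $n^{9/10}/8$. Let $Y_1,\dots,Y_m$ be the displacements of the corresponding independent fresh walks. Outside an event of probability $mn^{-20}$, we have $\|W_n-\sum Y_i\|\le n^{1/5}$. Each $Y_i$ has length at least $n^{3/10}/2$ with probability at least $1/2$.

With probability $1-o(1)$, at least $m/4$ of the $Y_i$ are this long. By (6), with probability $1-o(1)$,
$$\big\|\textstyle\sum Y_i\big\|^2\ge mn^{3/5}/32\ge4n^{2/3}.$$
This proves (a).

For (b), some $Y_i$ is this long except with probability $2^{-m}$. Condition on all the lengths and on the other vectors, and apply (4). We get
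$$\mathbb P(\|W_n\|\le n^{1/4})\le mn^{-20}+2^{-m}+(4n^{-1/20})^{d-1}\le n^{-19}.\qquad\blacksquare$$

**Lemma 3 (avoiding sparse sets).** Let $r_0\ge\rho_0^{1/2}$. Suppose that a Borel set $A$ satisfies $|A\cap B(x,r)|\le r^{d/10}$ for all $r\ge r_0$. Outside an event of probability $r_0^{-50}$, both of the following hold:

- $\|W_j\|>r_0$ for all $r_0^4\le j<N$;
- $x+W$ does not land in $A\setminus B(x,r_0)$ before time $N$.

*Proof.* By Lemma 2(b), outside an event of probability $r_0^{-70}$ we have $\|W_j\|>j^{1/4}$ for all $r_0^4\le j<N$. This gives the first assertion.

On the same event, for $r=2^ir_0$ with $i\ge0$, all visits of $x+W$ to $B(x,2r)$ before time $N$ occur before time $(2r)^4$. By (7), the probability of landing in $A\cap(B(x,2r)\setminus B(x,r))$ by time $(2r)^4$ is at most
$$(2r)^{4+d/10}r^{-d/3}\le r^{-d/5}.$$
Sum over $i$. $\blacksquare$

**Lemma 4 (entering a half-space).** Let $e$ be a unit vector, and let $h\ge d^4$ satisfy $h^5<N$. There is an integer $1\le s\le h^5$ such that
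$$\mathbb P\big(W_j\cdot e\ge1/d\text{ for }1\le j\le s,\ \ W_s\cdot e\ge h\big)\ge h^{-10}.$$

*Proof.* Let $m=\lceil h^4\rceil$. By Lemma 2(a) and (5), $\mathbb P(W_m\cdot e\ge2h)\ge1/6$. Decompose this event according to the time at which $W_j\cdot e$ is minimal on $[0,m]$. We find a deterministic $t<m$ such that, with $u=m-t$,
$$\mathbb P\big((W_{t+j}-W_t)\cdot e\ge0\text{ for }j\le u,\ \ (W_{t+u}-W_t)\cdot e\ge2h\big)\ge\frac1{6m}. \tag{8}$$

Suppose first that $h<d^8$. Lemma 1 lets us replace $W$ by $S$. Precede a path of the type in (8) by one step with $S_1\cdot e\ge1/d$, which has probability at least $1/3$. With $s=u+1$, the required probability is at least $1/(18m)-2e^{-cd}\ge h^{-10}$.

For $h\ge d^8$, use induction over the ranges $[d^{2^i},d^{2^{i+1}})$. The lemma holds for $\sqrt h$, with some time $s'\le h^{5/2}$. By (8) and $(\mathrm C_m)$, with probability at least $1/(7m)$ a fresh walk satisfies
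$$W_j\cdot e\ge-m^\eta\ \text{ for } j\le u,\qquad W_u\cdot e\ge2h-m^\eta .$$
Apply $(\mathrm C_{2m})$ with lengths $s'$ and $u$. Since $\sqrt h\ge2(2m)^\eta+1$, the required event with $s=s'+u$ has probability at least
$$\frac{h^{-5}}{7m}-(2m)^{-20}\ge h^{-10}.\qquad\blacksquare$$

## 4. Escaping from an arbitrary set

**Lemma 5.** Let $\rho\ge\rho_0$, $V=\rho^D$ and $n=\lceil\rho^5\rceil$, and assume $V\le N^2$. Let $F$ be a Borel set with $|F\cap B(z,\rho)|\ge V$ and $|F|\le V^2$. Put
$$q(x)=\mathbb P(x+W_j\notin F\text{ for }1\le j\le n),\qquad F_*=\{x\in F\cap B(z,3\rho):q(x)\ge n^{-2}\}.$$
Then $|F_*|\ge V^{1/2}$.

For a random walk this would follow from a last-exit decomposition. Here the path after its last exit is only approximately fresh. We therefore apply the decomposition to a thickening of $F$, and use Lemma 4 to move the starting point back into $F$.

*Proof.* Note that $2n<N$.

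**Step 1: last exits.** Let $G\supset F$ be a Borel set with $|G|\le V^3$. For $0\le t<n$, define
$$\mathcal L_t(y)=\{y+W_{t+j}-W_t\notin G\text{ for }1\le j\le n\}.$$
Let $G_*$ be the set of $y\in G\cap B(z,2\rho)$ such that $\mathbb P(\mathcal L_t(y))\ge1/(8n)$ for some $t<n$. We claim that
$$|G_*|\ge V/(4n). \tag{9}$$

Write $g(r)=|G\cap B(z,r)|$. Since $2^{\lfloor\sqrt\rho\rfloor}>V^2$, there is $r\in[\rho,2\rho-\sqrt\rho]$ with $g(r+\sqrt\rho)\le2g(r)$.

For $x\in G\cap B(z,r)$, apply Lemma 3 to $G$ with $r_0=\sqrt\rho$. With probability at least $1/2$, the last time $t\in[0,2n]$ with $x+W_t\in G$ satisfies $t<n$ and $\|W_t\|\le\sqrt\rho$. Then $\mathcal L_t(x+W_t)$ occurs. Integrate over $x$, substituting $y=x+W_t$ for each realization of $W$ and each $t$. This gives
$$\frac{g(r)}2\le\sum_{t<n}\int_{G\cap B(z,r+\sqrt\rho)}\mathbb P(\mathcal L_t(y))\,dy\le n|G_*|+\frac{g(r)}4 .$$
Since $g(r)\ge V$, (9) follows.

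If $n\le n_*$, take $G=F$. By Lemma 1, each $y\in G_*$ has $q(y)\ge1/(8n)-2e^{-cd}\ge n^{-2}$, so (9) proves the lemma. From now on assume $n>n_*$.

**Step 2: thickening.** Set
$$b=(2n)^\eta,\qquad h=n^{2\eta},\qquad R=h^{20},\qquad \varepsilon=n^{-10},\qquad Q=R^d/\varepsilon .$$
Then $b\le h/10$, $h\ge d^4$, $h^5\le n$ and $R\le\rho$. Also $Q=V^{o(1)}$, because $\eta d=o(D)$. By (3), $\mathbb P(\ell_{2n}>b)\le n^{-20}$. Take
$$G=F\cup\{y:|F\cap B(y,R)|\ge\varepsilon\}.$$
By Fubini's theorem, $|G|\le(1+Q)|F|\le V^3$.

For $y\in G_*$, let $r_y$ be the largest $r\le R$ with $|F\cap B(y,r)|\le\varepsilon$. Step 3 will show that
$$q(x)\ge n^{-2}\qquad\text{for every }x\in B(y,r_y). \tag{10}$$
Given (10), each $y\in G_*$ either belongs to $F_*$ or satisfies $|F_*\cap B(y,R)|\ge\varepsilon$. Fubini's theorem then gives $|G_*|\le(1+Q)|F_*|$, and the lemma follows from (9).

**Step 3: proof of (10).** Fix $y\in G_*$ and $t<n$ with $\mathbb P(\mathcal L_t(y))\ge1/(8n)$. This probability exceeds $\mathbb P(\ell_{2n}>b)$, so some point outside $G$ lies within distance $b$ of $y$. Hence $r_y\ge R-b$.

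By $(\mathrm C_{2n})$, with probability at least $1/(9n)$ a fresh walk $W'$ has each of $y+W'_1,\dots,y+W'_n$ within distance $b$ of a point outside $G$. In that case
$$|F\cap B(y+W'_j,R-b)|<\varepsilon\qquad(1\le j\le n). \tag{11}$$

Fix $x\in B(y,r_y)$. Let $e$ be the unit vector pointing from $x$ to $y$, chosen arbitrarily if $x=y$. Take $s\le h^5$ from Lemma 4, and apply $(\mathrm C_{2n})$ with lengths $s$ and $n$. With probability at least $h^{-10}/(9n)-2n^{-20}$, all of the following hold:

- $W$ satisfies the event in Lemma 4;
- the first $s+n$ steps of $W$ have length at most $b$;
- $W'$ satisfies (11);
- $\|W_{s+j}-W_s-W'_j\|\le b$ for $j\le n$.

Work on this event. For $1\le j\le s$ we have $\|W_j\|\le h^6$. If $\|x-y\|\le R/2$, then $\|x+W_j-y\|\le R-h$. Otherwise,
$$\|x+W_j-y\|\le\|x-y\|-W_j\cdot e+\frac{\|W_j\|^2}{2\|x-y\|}\le r_y-W_j\cdot e+h^{-8}.$$
In both cases,
$$x+W_j\in B(y,r_y)\ \text{ for }1\le j\le s,\qquad \|x+W_s-y\|\le R-h+1 .$$
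The second bound implies $B(x+W_{s+j},2b)\subset B(y+W'_j,R-b)$ for $1\le j\le n$.

Therefore, on this event, a landing in $F$ at a time $i\le n$ is of one of two kinds.

- If $i\le s$, it is a landing in the fixed set $F\cap B(y,r_y)$, which has volume at most $\varepsilon$.
- If $i>s$, it is a landing in $F\cap B(x+W_{i-1},b)$, and by (11) this set has volume less than $\varepsilon$.

In each case the target set is determined by $W_0,\dots,W_{i-1}$. By the density bound (1), each kind of landing has unconditional probability at most $\varepsilon$ for each $i$. Thus
$$q(x)\ge\frac{h^{-10}}{9n}-2n^{-20}-2n\varepsilon\ge n^{-2}.\qquad\blacksquare$$

## 5. Crowded regions form small clusters

The next lemma limits the number of chances to escape that the walk can accumulate. Its proof is a version of the Kac–Khas'minskii moment argument.

**Lemma 6.** Let $w:\mathbb R^d\to[0,1]$ be Borel. For a deterministic set $A$, define
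$$\phi(y,A)=w(y)\,\mathbb P\Big(y+W_j\notin A\text{ for }1\le j<N,\ \ \sum_{j=1}^{N-1}w(y+W_j)\le1\Big).$$
The explored set of a fresh walk satisfies
$$\mathbb E\exp\Big(\frac14\int_{E_N}\phi(y,E_N)\,dy\Big)\le2 .$$

*Proof.* Start the chain from an arbitrary state. Put $E_t^y=E_t\cup B(X_t,\|y-X_t\|)$, and for $n\le N$ let
$$H_n=\sum_{t=0}^{n-1}\int_{E_{t+1}\setminus E_t}\phi(y,E_t^y)\,dy .$$
By (2) and then the restart property,
$$\mathbb EH_n=\mathbb E\sum_{t=1}^n\phi(X_t,E_t)\le\mathbb E\sum_{t=1}^Nw(X_t)\,\mathbf 1\Big\{\sum_{t<u\le N}w(X_u)\le1\Big\}\le2 .$$
For the last inequality, take the first $t$ whose indicator is one. It contributes at most one, and all later times together contribute at most one.

Order the explored points by $t$, and then by their distance from $X_t$. Ties have zero volume. Let $H^{t,y}$ be the part of $H_n$ contributed by points after $y$. Then
$$H_n^m=m\sum_{t<n}\int_{E_{t+1}\setminus E_t}\phi(y,E_t^y)\,(H^{t,y})^{m-1}dy .$$
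Fix $y$, and condition on $\mathcal F_t$ and on $y\in E_{t+1}\setminus E_t$. By (1), the continuation is the chain started from $(X_t,E_t^y)$, and $H^{t,y}$ is its variable $H_{n-t}$.

Induction on $m$ now gives $\mathbb EH_n^m\le2^mm!$ for all starting states and all $n\le N$. So $\mathbb Ee^{H_N/4}\le2$. Finally, $\phi(y,A)$ decreases as $A$ grows, so for a fresh walk $H_N\ge\int_{E_N}\phi(y,E_N)\,dy$. $\blacksquare$

Fix a maximal $1$-separated set $\Gamma\subset\mathbb R^d$. Every point is within distance one of $\Gamma$, and a ball of radius $r$ contains at most $(2r+1)^d$ points of $\Gamma$.

For a fresh walk and $z\in\Gamma$, call $(z,k)$ a *defect of level $k$* if $k\ge0$ is the largest index with $|E_N\cap B(z,\rho_k)|\ge V_k$. Since $V_{j+1}=\rho_j^{2D}$, every Borel set $A$ satisfies
$$|A\cap B(z,\rho_j)|\le V_j\ \text{ for all } j>k\quad\Longrightarrow\quad|A\cap B(z,r)|\le r^{2D}\ \text{ for all } r\ge\rho_k. \tag{12}$$

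Put $R_k=\rho_k^{20}$. A *$k$-witness at* $x\in\Gamma$ is a deterministic set of pairs, defined recursively to be one of the following:

- a singleton $\{(z,k)\}$ with $z\in\Gamma\cap B(x,R_k)$;
- if $k\ge1$, the union of four $(k-1)$-witnesses at points of $\Gamma\cap B(x,R_k/2)$ whose mutual distances are at least $R_k/20$.

A $k$-witness at $x$ has at most $4^k$ elements, and their centres lie in $B(x,R_k)$. A witness *occurs* if all its elements are defects. Its *weight* is $\prod_{(z,j)}\exp(-V_j^{1/3})$, where the product is over its elements.

**Lemma 7.** For every witness, the probability that it occurs and $|E_N|\le N^2$ is at most twice its weight.

*Proof.* We may assume that $V_j\le N^2$ for each element $(z,j)$, since otherwise the probability is zero. Associate to $(z,j)$ the ball $B(z,3\rho_j)$.

Fix an element $(z,j)$. Write $\rho=\rho_j$, take $x\in B(z,3\rho)$, and let $U$ be the union of the balls of the other elements. The recursive definition arranges the elements as the leaves of a tree. Suppose that the lowest common ancestor of $(z,j)$ and another element is an $i$-witness. Then $i>j$, the other ball has radius at most $3\rho_{i-1}$, and its distance from $x$ is at least
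$$R_i/20-2R_{i-1}-6\rho_{i-1}>R_i/40 .$$
So the balls are disjoint, and $U\cap B(x,6\rho)=\emptyset$. If $U$ meets $B(x,r)$, let $i$ be the largest index with $R_i/40\le r$. Then
$$|U\cap B(x,r)|\le4^i(3\rho_{i-1})^d\le\rho_i^d\le(40r)^{d/20}. \tag{13}$$

Let $n_j=\lceil\rho_j^5\rceil$. We apply Lemma 6 with
$$w=\sum_{(z,j)}n_j^{-1}\mathbf 1_{B(z,3\rho_j)}.$$

Fix a realization of $E_N$ for which $(z,j)$ is a defect. Lemma 5 applies to $F=E_N\cap B(z,10\rho)$. Let $x\in F_*$. By (12) and (13), Lemma 3 applies to $E_N\cup U$ at $x$, with $r_0=6\rho$. Thus, with probability at least $n_j^{-2}-\rho^{-50}\ge n_j^{-2}/2$, an independent fresh walk translated to $x$ has these properties before time $N$:

- it does not land in $F$ during its first $n_j$ steps;
- it is outside $B(x,6\rho)$ after time $n_j$;
- it never lands in $(E_N\cup U)\setminus B(x,6\rho)$.

We have $B(z,3\rho)\subset B(x,6\rho)\subset B(z,10\rho)$. So this walk never lands in $E_N\cup U$, and it lands in $B(z,3\rho)$ at most $n_j$ times. Hence $\phi(x,E_N)\ge n_j^{-3}/2$ for $x\in F_*$, and
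$$\int_{E_N\cap B(z,3\rho)}\phi(x,E_N)\,dx\ge\tfrac12V_j^{1/2}n_j^{-3}\ge4V_j^{1/3}.$$
If the witness occurs, we can sum this bound over its disjoint balls. Lemma 6 and Markov's inequality finish the proof. $\blacksquare$

**Lemma 8.** Let $K=V_0^{1/4}$. The total weight of the $k$-witnesses at any point of $\Gamma$ is at most $\exp(-4^kK)$.

*Proof.* Let $Z_k$ be the supremum of this total weight over $\Gamma$. Put $m_k=\rho_k^{21d}\ge(2R_k+1)^d$. Then
$$Z_k\le m_ke^{-V_k^{1/3}}+m_k^4Z_{k-1}^4,$$
where the second term is absent for $k=0$. Since $m_k=m_{k-1}^2$, the numbers $\zeta_k=m_k^5Z_k$ satisfy
$$\zeta_k\le m_k^6e^{-V_k^{1/3}}+\tfrac12\zeta_{k-1}^4 .$$
We have $V_k^{1/3}=V_0^{2^k/3}$ and $\log m_k=21d^{5/4}2^k$. So the first term is at most $\frac12\exp(-4^kK)$ for every $k\ge0$. Induction gives $Z_k\le\zeta_k\le\exp(-4^kK)$. $\blacksquare$

Call a state $(x,A)$ *thin* if there is $z\in\Gamma\cap B(x,1)$ such that
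$$|A\cap B(z,\rho_k)|<V_k\qquad\text{for all }k\ge0 .$$
A time is thin if the state at that time is thin. Put $L=N^{\eta/4}$. Since $N>n_*$, we have $L\ge(\log N)^3$.

**Proposition 9.** Outside an event of probability $N^{-21}$, a fresh walk has $\ell_N\le L$, and every run of consecutive non-thin times in $[0,N]$ contains at most $L$ times.

*Proof.* Realize the walk on the original Poisson process $\chi$. Outside an event of probability $e^{-cN}$, we have $|E_N|\le2N$. Then $\ell_N\le(2N)^{1/d}\le L$, and the walk stays in $B(0,N^2-1)$ up to time $N$. The set $\Gamma_N=\Gamma\cap B(0,N^2)$ has at most $N^{3d}$ points.

Let $k\ge0$ be minimal with $4^kK\ge d^2\log N$. By Lemmas 7 and 8, after discarding a further event of probability at most
$$2N^{3d}\sum_{j\ge k}e^{-4^jK}\le N^{-23},$$
no $j$-witness with $j\ge k$ at a point of $\Gamma_N$ occurs. In particular, all defects centred in $\Gamma_N$ have level less than $k$.

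Choose $z_t\in\Gamma\cap B(W_t,1)$. If $t\le N$ is not thin, then $(z_t,k_t)$ is a defect for some $k_t<k$, because $E_t\subset E_N$. So if $k=0$, every time is thin and we are done. Assume $k\ge1$.

For a non-thin time $t<N$, the next step is shorter than $\rho_{k_t}/2$. Otherwise $E_N\cap B(z_t,\rho_{k_t+1})$ would have volume at least $(\rho_{k_t}/2)^d>V_{k_t+1}$, contradicting the definition of $k_t$. Hence
$$\|z_{t+1}-z_t\|\le\rho_{k_t}.$$

*Claim.* Suppose that the times $a,\dots,b-1$ are non-thin with levels at most $j$, and that $z_b$ is the first point of $z_a,z_{a+1},\dots$ outside $B(z_a,R_j)$. Then a $j$-witness at $z_a$ occurs.

We prove this by induction on $j$. If one of these times has level $j$, use a singleton witness. This covers $j=0$. Otherwise all levels are at most $j-1$, and successive points are at most $\rho_{j-1}$ apart. For $i=1,2,3,4$, let $x_i$ be the first point of the sequence at distance at least $iR_j/10$ from $z_a$. These points lie in $B(z_a,R_j/2)$ and are at least $R_j/20$ apart. After reaching $x_i$, the sequence leaves $B(x_i,R_{j-1})$ by time $b$. The induction hypothesis gives four occurring $(j-1)$-witnesses, which proves the claim.

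Taking $j=k$, we see that during a non-thin run beginning at time $a$, the walk stays in $B(z_a,R_k+1)$. By the minimality of $k$,
$$d\log(R_k+1)\le21d^{5/4}4^k\le84\,d^{13/4}K^{-1}\log N\le\tfrac12\log L .$$
So this ball has volume at most $\sqrt L$. By the Poisson tail bound, outside an event of probability $N^{3d}e^{-L}\le N^{-23}$, every such ball centred in $\Gamma_N$ contains at most $L-1$ points of $\chi$. The walk never revisits a point, so the run contains at most $L$ times. $\blacksquare$

## 6. Closing the induction

**Lemma 10.** Let $(X_1,E_1)$ be obtained by one step from a thin state $(x,A)$, and let $W$ be an independent fresh walk. Then
$$\mathbb P(X_1+W_j\in E_1\text{ for some }1\le j<N)\le1/4 .$$

*Proof.* Let $z$ be as in the definition of a thin state. Put $F=A\cap B(z,\rho_0)$ and $u=X_1-x$. Since $|F|\le V_0$, we have $\mathbb P(\|u\|>2)\le\exp(V_0-2^d)=o(1)$.

When $\|u\|\le2$, (12) shows that Lemma 3 applies to $E_1$ at $X_1$, with $r_0=\rho_0/2$. By Lemmas 3 and 1, at a cost of $o(1)$ it remains to consider the events
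$$X_1+S_j\in F\cup B(x,\|u\|),\qquad1\le j\le\rho_0^4 .$$

By Lemma 1 and (5), outside an event of probability $e^{-cd}$ we have $\|u\|\le2$ and
$$\|u+S_j\|^2-\|u\|^2\ge\|S_j\|\,(\|S_j\|-0.04)>0 .$$
This excludes the ball $B(x,\|u\|)$.

By (1), $X_1+S_{j-1}$ has a density bounded by one, so its $L^2$ norm is at most one. By Cauchy–Schwarz, $\mathbb P(X_1+S_j\in F)\le\|f*\mathbf 1_F\|_2$. Also, by Young's inequality and Lemma 1,
$$\|f*\mathbf 1_F\|_2^2=\int_F f*f*\mathbf 1_F\le|F|^{3/2}\|f*f\|_2\le V_0^{3/2}e^{-cd}.$$
Since $V_0$ and $\rho_0$ are $e^{o(d)}$, a union bound over $j$ gives total probability $o(1)$. $\blacksquare$

**Proof of $(\mathrm C_N)$.** Let $s+t\le N$. Run a fresh walk $X$ for $s$ steps, and start a second chain $X'$ from $(0,\emptyset)$. Continue in rounds, each with two phases.

1. Run $X$ alone until its state is thin, and then for one more step. Then do the same for $X'$.
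2. Drive both chains with the same new Poisson processes. Let $W''$ be the fresh walk driven by these processes, and let $(y,A)$ and $(y',A')$ be the two states at the start of this phase. End the round with the first step at which $y+W''$ lands in $A$ or $y'+W''$ lands in $A'$.

Stop the procedure as soon as either chain has made $t$ steps within it. Then extend both chains to time $N$ using independent processes.

Each step uses a new Poisson process, and the choice of which chains use it depends only on the past. So $X$ and $X'$ are fresh walks, and $X'$ is independent of $(X_0,\dots,X_s)$.

Phase 2 has at most $N-1$ steps. By Lemma 10, given the history at its start, a round is completed with probability at most $1/2$. Hence, outside an event of probability $N^{-21}$, at most $J=\lceil21\log_2N\rceil$ rounds begin. Discarding another event of probability $2N^{-21}$, we may assume that both chains satisfy the conclusions of Proposition 9.

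By the restart property, the two chains have equal increments during phase 2, except possibly at the step that ends the round. So the total number of unmatched steps of the two chains is at most $I=2J(L+2)$.

Suppose that at some moment $X$ and $X'$ have made $i$ and $i'$ steps within the procedure. Then
$$|i-i'|\le I,\qquad\|X_{s+i}-X_s-X'_{i'}\|\le IL .$$
For each $j\le t$ there is a moment with $\max(i,i')=j$. Therefore
$$\max_{j\le t}\|X_{s+j}-X_s-X'_j\|\le2IL\le L^4=N^\eta .$$
The discarded events have total probability at most $3N^{-21}\le N^{-20}$. $\blacksquare$

Thus there is an absolute $d_0$ such that $(\mathrm C_n)$ holds for all $n\ge1$ and all $d\ge d_0$. In particular, Lemma 2 holds with no upper bound on $n$.

This already answers the greedy walk problem for $d\ge d_0$. By Lemma 2(b) and Borel–Cantelli, almost surely $T(r)=O(r^4)$, whereas the number of Poisson points in $B(0,r)$ is asymptotic to $r^d$.

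## 7. Proof of the Theorem

**Moments.** Let $M_n=\max_{j\le n}\|W_j\|$. Since $M_n\le n\ell_n$, (3) gives $\|M_n\|_{L^8}\le n^2$. By Hölder's inequality, the maximal error in $(\mathrm C_n)$ has $L^4$ norm at most
$$n^\eta+3n^2n^{-20/8}\le4n^\eta .$$

Put $a_n=(\mathbb E\|W_n\|^2)^{1/2}$. Fresh walks are centred, so
$$\big|a_{s+t}-(a_s^2+a_t^2)^{1/2}\big|\le4(s+t)^\eta. \tag{14}$$
Taking $s=t$ shows that $a_n/\sqrt n$ converges along powers of two to some finite $\alpha\ge0$. More precisely, with an absolute constant $C$,
$$|a_n-\alpha\sqrt n|\le Cn^\eta\qquad(n=2^k). \tag{15}$$
By (14), the errors $\delta_n=|a_n-\alpha\sqrt n|$ satisfy $\delta_{s+t}\le\delta_s+\delta_t+4(s+t)^\eta$. Writing $n$ in binary gives $\delta_n\le Cn^\eta\log(2n)$ for all $n$.

Lemma 2(a) gives $a_n\ge n^{1/3}/2$ for $n\ge d$, which forces $\alpha>0$. Define $\sigma_d^2=\alpha^2/d$. For fixed $n$, Lemma 1 and the $L^8$ bound give $a_n^2\to n$ as $d\to\infty$. With (15), this proves $d\sigma_d^2\to1$.

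From now on $d$ is fixed, and constants may depend on it. Put $b_n=(\mathbb E\|W_n\|^4)^{1/4}$. For independent copies, $\mathbb E\|W_n+W'_n\|^4\le2b_n^4+6a_n^4$. Hence
$$b_{2n}\le2^{1/4}b_n+C\sqrt n,\qquad\|M_{2n}\|_{L^4}\le2^{1/4}\|M_n\|_{L^4}+b_n+Cn^\eta .$$
Iterating along powers of two, and using that $M_n$ is increasing, we obtain
$$\mathbb EM_n^4\le Cn^2. \tag{16}$$

**Part 3.** Fix a horizon $\tau>0$. Put $u=\lceil n^{3/4}\rceil$ and $m=\lceil\tau n/u\rceil$. With probability tending to one, the walk on $[0,mu]$ is within $m(mu)^\eta=o(\sqrt n)$ of a concatenation of $m$ independent fresh walks of length $u$.

By isotropy, the displacements of these blocks are centred, with covariance matrix $(a_u^2/d)\,\mathrm{Id}$, and $a_u^2/d\sim\sigma_d^2u$. By (16),
$$m\,\mathbb EM_u^4/n^2\to0 .$$
This is Lyapunov's condition. It also shows that the largest oscillation inside a block is $o(\sqrt n)$ in probability. Donsker's theorem for triangular arrays proves part 3.

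**A small-ball bound.** We claim that
$$\mathbb P(\|W_n\|\le\varepsilon\sqrt n)\le C\varepsilon^{20}\qquad(n^{-1/2}\le\varepsilon\le1). \tag{17}$$
By part 3, and because $W_j\ne0$ almost surely, there is $c>0$ such that $\mathbb P(\|W_j\|\ge c\sqrt j)\ge1/2$ for all $j\ge1$.

Repeat the proof of Lemma 2(b) with $m=\lfloor\varepsilon^{-1/2}\rfloor\le n^{1/4}$ blocks, each of length at least $n/(2m)$. The probability in (17) is at most
$$mn^{-20}+2^{-m}+\Big(C(\varepsilon\sqrt n+mn^\eta)\sqrt{m/n}\Big)^{d-1}.$$
Here $\varepsilon\sqrt m\le\varepsilon^{3/4}$ and $m^{3/2}n^{\eta-1/2}\le n^{-1/10}\le\varepsilon^{1/5}$. So each of the three terms is at most $C\varepsilon^{20}$.

**Part 2.** For $r\ge1$,
$$r^{-2}\,\mathbb ET(r)=\int_0^\infty\mathbb P\big(\|W_{\lfloor tr^2\rfloor}\|\le r\big)\,dt .$$
By (17), the integrand is at most $C\min(1,t^{-10})$. By part 3 and dominated convergence, the integral tends to the expected time that the limiting process spends in the unit ball. For standard Brownian motion this expected time is $1/(d-2)$, so the limit is $1/((d-2)\sigma_d^2)$.

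**Part 1.** By (16) and Borel–Cantelli along powers of two, almost surely $\|W_n\|\le n^{1/2+o(1)}$.

For the lower bound, fix $\gamma\in(0,1/10)$, and let $n$ be a large power of two. Cut $[n,2n]$ into $O(n^{8\gamma})$ intervals with integer endpoints and length at most $n^{1-8\gamma}$.

By (17), except with probability $Cn^{-12\gamma}$, the walk is outside $B(0,3n^{1/2-\gamma})$ at all the endpoints. By $(\mathrm C_{2n})$ and (16), except with probability
$$Cn^{8\gamma}(n^{-12\gamma}+n^{-20}),$$
during each interval the walk stays within distance $2n^{1/2-\gamma}$ of its position at the left endpoint.

These probabilities are summable along powers of two. So almost surely, for all large such $n$,
$$\min_{n\le j\le2n}\|W_j\|\ge n^{1/2-\gamma}.$$
Since $\gamma$ is arbitrary, $\|W_n\|=n^{1/2+o(1)}$ almost surely, and therefore $T(r)=r^{2+o(1)}$. Almost surely $B(0,r)$ contains $(1+o(1))r^d$ points of $\chi$, so the visited points have density zero. $\blacksquare$
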